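\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\numberwithin{equation}{section}

\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\PP}{{\mathbf P}}
\newcommand{\hfami}{{\mathcal H}}
\newcommand{\xfami}{{\mathcal X}}
\newcommand{\zfami}{{\mathcal Z}}
\newcommand{\piorb}{\pi_1^{orb}}

\begin{document}

\title{$\pi_1$ of strata of abelian differentials and cylinder twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the strata of abelian differentials of genus $g$ with $n$ zeroes and
labelled horizontal separatrices. In every genus, the fundamental group of each
connected component is generated by $2g+n-1$ cylinder twists and is a quotient
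of an Artin group, with a single exception. Commutation and dual braid relations
among the twists present a central extension of this group.

The exception lies over the even component of $\hfami_4(2,2,2)$. It maps onto
the Fermat cubic, and its fundamental group modulo the twists is $\ZZ^2$.
\end{abstract}

\maketitle

\section{Introduction}

The discriminant complement of an isolated hypersurface singularity has a
fundamental group with one generator for each vanishing cycle of a distinguished
basis. We show that strata of abelian differentials have the same property.
The vanishing cycles are replaced by core curves of flat cylinders.

The stratum $\hfami_g(m_1,\dots,m_n)$ classifies pairs $C,\omega$ of a curve of
genus $g$ and a holomorphic differential with zeroes of orders $m_i$. Its
dimension is $d=2g+n-1$. Kontsevich and Zorich determined its connected
components \cite{kz}. They also conjectured that these are aspherical, with
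orbifold fundamental groups commensurable with mapping class groups \cite{kz0}.
Asphericity fails in general, by work of Chen, Huang, Qiu and Yu \cite{chqy}.
We are concerned with the groups themselves:
\begin{quotation}
Which loops generate the fundamental group of a stratum?\\[2mm]
Which relations hold among them?
\end{quotation}

In low genus there are answers from algebraic geometry. Looijenga and Mondello
\cite{lm} treat genus $3$. Giannini \cite{gia} and L\"onne \cite{loe} identify
$\piorb\PP\hfami_4^{ev}(6)$ with the Artin group of type $E_8$ modulo its centre,
and L\"onne extends the description by discriminant complements to trigonal
loci in higher genus. Chen and Yu \cite{cy} show that further strata of genus at
most $5$ are discriminant complements.

In higher genus most is known about the image in the mapping class group.
Calderon and Salter \cite{cs} determine it for $g\geq5$ and generate it by Dehn
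twists, see also \cite{ham}. The monodromy can have a large kernel \cite{gia},
although Salter \cite{sal} proves it injective for strata of low codimension.
For arbitrary strata, the loops in the Rauzy diagram generate the fundamental
group once a separatrix is marked \cite{bdggs}.
\medskip

A twist in a cylinder does not permute the horizontal separatrices, so we
work on the finite cover where they have names. We allow marked points, which
count as zeroes of order $0$.

\begin{defi}
The germs of horizontal separatrices are called \emph{prongs}. Outgoing and
incoming prongs alternate around each zero. A \emph{scheme} $\rho$ is a
collection of such alternating cycles of names, one for each zero. Its
\emph{size} is the number $N=\sum(m_i+1)=d-1$ of outgoing prongs.

Let $\xfami(\rho)$ be the moduli space of differentials with prongs named
according to $\rho$. It is a smooth variety and a finite cover of the stratum.
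Its connected components $X$ are the \emph{labelled components}.

Shearing a flat cylinder by one full turn defines a loop in $X$, called a
\emph{twist}. We write $T(X)\subset\pi_1X$ for the normal subgroup generated by
all twists, and $Q(X)=\pi_1X/T(X)$.
\end{defi}

\begin{thm}\label{main}
Let $X$ be a labelled component. If $X$ lies over $\hfami_4^{ev}(2,2,2)$,
possibly with marked points, then $Q(X)\cong\ZZ^2$. In all other cases
\[
\pi_1X\quad=\quad T(X).
\]
\end{thm}

The group $T(X)$ can be read off a single surface $q=(C,\omega)$. Call $q$
\emph{generic} if it has no horizontal and no vertical saddle connection. An
\emph{upward curve} is an oriented simple closed curve, missing the zeroes, along
which $\operatorname{Im}\omega$ is positive. Let $G(q)$ be the group with a
generator $t_c$ for each upward curve $c$, taken up to isotopy through upward
curves, and relations
\begin{equation}\label{rel}
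\begin{array}{ll}
t_at_b=t_bt_a & \text{if $a$ and $b$ are disjoint,}\\[1mm]
t_at_b=t_bt_{a+b}=t_{a+b}t_a & \text{if $b$ crosses $a$ exactly once, from left to right.}
\end{array}
\end{equation}
Here $a+b$ is the upward curve obtained by smoothing the crossing. The relations
have the form familiar from the dual presentation of braid groups \cite{bkl} and
from Gervais' presentation of mapping class groups \cite{ger}.

\begin{thm}\label{pres}
Let $X$ be a labelled component of genus $g\geq2$ and let $q\in X$ be generic.
The twists along upward curves define a central extension
\[
1\quad\longrightarrow\quad K\quad\longrightarrow\quad G(q)
\quad\longrightarrow\quad T(X)\quad\longrightarrow\quad 1 .
\]
All $t_c$ are conjugate in $G(q)$, and $d$ of them generate it.
\end{thm}

Generators are provided by any permutation of $d$ intervals in a Rauzy class of
$X$. Its \emph{inversion graph} has the intervals as vertices, two of them being
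joined if the permutation reverses their order.

\begin{cor}\label{artin}
Let $X$ be a labelled component of genus $g\geq2$ which does not lie over
$\hfami_4^{ev}(2,2,2)$. Then $\pi_1X$ is a quotient of the Artin group of the
inversion graph of any permutation in a Rauzy class of $X$. Moreover $H_1(X,\ZZ)$
is cyclic, finitely many of the relations \eqref{rel} suffice, and every smooth
compactification of $X$ is simply connected.
\end{cor}

The next statement carries the Artin generators of $\piorb\PP\hfami_4^{ev}(6)$
over to all genera.

\begin{cor}\label{minimal}
For $g\geq2$, the orbifold fundamental group of every component of
$\PP\hfami_g(2g-2)$ is a quotient of an Artin group with $2g$ generators, which
map to twists.
\end{cor}

We do not determine the central subgroup $K$, nor an explicit finite set of
relations.

Several ideas are taken from earlier work. Cycles with a fixed winner in the
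Rauzy diagram were identified with Dehn twists in \cite{amy,gr}. Presentations
are transported along mutations in \cite{gm,kq}. The proof of
Prop.~\ref{reduction} adapts the argument of Bridgeland and Smith that walls have
ends \cite{bs}. The initial cases of our induction rest on the correspondence
between differentials and Gorenstein singularities \cite{pin,loo,cy}.

We first prove Theorem \ref{pres}. Then we reduce Theorem \ref{main} to a problem
on surfaces with one horizontal cylinder, and we settle the small strata by means
of discriminant complements. A further section supplies the combinatorial steps
for an induction on the size. The last two sections contain the induction and the
proofs of the corollaries.

\section{upward curves}

We regard a differential $\omega=\alpha+i\beta$ as a pair of closed real forms on
a fixed surface, with $\alpha\wedge\beta>0$ off the zeroes. The form $\beta$
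determines the measured horizontal foliation and the prongs. For given $\beta$ the
possible $\alpha$ form a convex set. Hence:
\begin{equation}\label{convex}
\text{two families with the same forms $\beta$ are canonically homotopic.}
\end{equation}

To \emph{graft} along an upward curve $c$ is to cut along $c$ and insert a
horizontal segment of constant length at each point. This does not change
$\beta$. After a long graft there is a flat cylinder whose core is obtained by
sliding $c$ along horizontal leaves. The twist $t_c$ is the loop which grafts,
shears this cylinder by a full turn, and undoes the graft. We choose its sense so
that a curve crossing $c$ from left to right acquires an upward copy of $c$.

The forms $\beta$ along this loop arise by cutting along $c$ and regluing with an
increasing shift. By \eqref{convex} they characterise $t_c$. A horizontal cylinder
becomes upward after a rotation, so every twist is freely homotopic to some
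$t_c^{\pm1}$.

We compose loops like maps. If a path in $X$ carries $c$ to $c'$ through upward
curves, then it conjugates $t_c$ to $t_{c'}$. The loop $t_a$ carries a curve
disjoint from $a$ to itself. If $b$ crosses $a$ once from left to right, then
$t_a$ carries $b$ to $a+b$, and $t_b^{-1}$ carries $a$ to $a+b$. So the relations
\eqref{rel} hold, and we have a homomorphism $\partial:G(q)\to\pi_1(X,q)$.

\begin{defi}
An open horizontal segment $J$ without zeroes is \emph{admissible} if it meets
every vertical separatrix, and each end of $J$ is joined to a zero by a vertical
segment, possibly of length $0$, which is disjoint from $J$. The first points of
the vertical separatrices on $J$ are its \emph{division points}.
\end{defi}

The vertical return map to such a $J$ exchanges $d$ intervals by an irreducible
permutation \cite{vee}. The segment and its permutation persist under small
deformations. Slit the surface along each vertical separatrix, from its zero
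until just before its division point, and call the remaining open surface $S_J$.
It is a thin rectangle around $J$ with $d$ bands attached. As a surface with
horizontal foliation it depends only on the permutation.

Define $G(J)$ like $G(q)$, using only curves and isotopies in $S_J$. Let $c_k$ be
the upward curve which runs once through the $k$-th band, and put $t_k=t_{c_k}$.
The curves $c_k,c_l$ can be taken to cross once if $k,l$ are adjacent in the
inversion graph, and to be disjoint otherwise. This graph is connected, because
the permutation is irreducible.

\begin{lemma}\label{surgery}
Every upward curve in $S_J$ is obtained from $c_1,\dots,c_d$ by repeatedly
smoothing two curves which cross once. Hence $t_1,\dots,t_d$ generate $G(J)$, and
all $t_c$ are conjugate.
\end{lemma}

\begin{proof}
A curve which crosses $J$ once is one of the $c_k$. If $c$ crosses $J$ more
often, reconnect two neighbouring strands crosswise near $J$. This yields two
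upward curves $a,b$ which cross once, with $c=a+b$. Both cross $J$ less often
than $c$.
\end{proof}

\begin{lemma}\label{iso}
If $q$ is generic and $J$ is admissible, then $G(J)\to G(q)$ is an isomorphism.
\end{lemma}

\begin{proof}
A right Rauzy step cuts $J$ at its rightmost division point. It gives an
admissible $J'$ with $S_{J'}\subset S_J$. If $k$ is the winner and $l$ the loser,
the new curves are $c'_l=c_k+c_l$ and $c'_j=c_j$ for $j\neq l$.

Repeating the combinatorial step with the same winner $k$ leads back to the
initial permutation after each neighbour of $k$ has lost once. All these
neighbours cross $c_k$ in the same direction. So the composite homomorphism is
conjugation by $t_k^{\pm1}$. Every step is the first step of such a cycle and the
last step of another, hence $G(J')\to G(J)$ is bijective. The same holds for left
steps.

Now let $J'\subsetneq J$ be any admissible segments. An end of $J'$ inside $J$ lies on
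a separatrix whose division point on $J$ is not in $J'$. Hence either the left or
the right step of $J$ still contains $J'$. The ends of all segments so obtained
lie on the finitely many vertical segments from the zeroes to $J'$. So finitely many
steps lead to $J'$, and $G(J')\cong G(J)$.

Finally, horizontal leaves are dense. Thus $J$ is the first term of an increasing
sequence of admissible segments whose slits shrink to the zeroes. The direct
limit of their groups is $G(q)$.
\end{proof}

\begin{lemma}\label{exist}
For $g\geq2$, the surfaces without an admissible segment lie in a countable union
of submanifolds of real codimension $3$.
\end{lemma}

\begin{proof}
Outside such a union, either there is no horizontal saddle connection, or all
vertical saddle connections are proportional in relative homology. In both cases
some segment $I$ of a non-singular horizontal leaf crosses all vertical saddle
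connections. In the first case this follows from density. In the second, follow a
leaf from one vertical saddle connection until it returns, and close it up. The
resulting cycle has non-zero intersection number with all of them. Then $I$ also
meets every minimal component of the vertical flow, hence every vertical
separatrix.

If the leaf is not closed, choose initial segments of all vertical separatrices
which are disjoint from $I$. Extend $I$ at both ends until it meets them. It does
so because both half-leaves accumulate at a zero. The result is admissible.

If the leaf is closed, remove from it the first point of a vertical separatrix
which is not a saddle connection. Such a separatrix exists. Otherwise the surface
is a union of vertical cylinders, and by proportionality every cycle in their
dual graph contains all edges. Then the graph is a circle and $g=1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pres}]
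Let $X^\circ$ be the open set of surfaces with an admissible segment. It has the
same fundamental group as $X$ by Lemma \ref{exist}. We claim that the groups
$G(J)$ form a local system on $X^\circ$.

Let $J_1,J_2$ be admissible throughout a small ball. By Lemma \ref{iso} each
generic point of the ball gives an isomorphism $G(J_1)\to G(J_2)$. We have to
show that all of these agree. At a point without horizontal saddle connection
there is a long admissible $J$ with $S_J\supset S_{J_1}\cup S_{J_2}$. At a point
without vertical saddle connection there is a short one with
$S_J\subset S_{J_1}\cap S_{J_2}$. In either case the homomorphisms induced by the
inclusions are constant nearby, so all nearby generic points give the same
isomorphism. The points with saddle connections in both directions have
codimension $2$ and do not disconnect the ball. This proves the claim.

Thus $\pi_1X$ acts on $G(q)$, and $\partial$ is equivariant for the action of
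$\pi_1X$ on itself by conjugation. So the image of $\partial$ is normal and
contains all twists, which means that it is $T(X)$.

The elements $h$ such that $\partial h$ acts as conjugation by $h$ form a
subgroup $H$ which is invariant under parallel transport. The kernel of
$\partial$ is central once we know that $H=G(q)$.

Take $J$ starting at a zero. The surfaces with such a segment and a given
permutation are parametrised by the convex set of suspension data
$\zeta\in\CC^d$ of \cite{vee}. Let $k$ be one of the two possible winners of a
right step, and move to a point where $\operatorname{Re}\zeta_k$ is large. There
$c_k$ is the core of a cylinder with period $\pm\sum\zeta_l$, the sum being over
the neighbours $l$ of $k$. The full cycle with winner $k$ replaces $\zeta_k$ by
$\zeta_k-\sum\zeta_l$ without changing the surface. The straight path between
these two data is a full shear of the cylinder. By the proof of Lemma \ref{iso}
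its monodromy sends $t_l$ to $t_{c_k+c_l}$ for the neighbours and fixes the other
generators. This is conjugation by the corresponding element $t_k^{\pm1}$, so
$t_k\in H$.

Now run Rauzy induction on $q$. Each step conjugates the generator of the loser
by that of the winner, which is in $H$, and every interval eventually wins. Hence
$H$ contains $t_1,\dots,t_d$. The remaining claims are in Lemma \ref{surgery}.
\end{proof}

\section{walls and diagrams}

A \emph{letter} of a scheme $\rho$ is a pair $w=(i,j)$ of an outgoing and an
incoming prong which are not adjacent. We think of it as a horizontal saddle
connection. The \emph{contraction} $\rho/w$ is the scheme of size $N-1$ given by
\[
(i\,P),\,(j\,P')\;\mapsto\;(P\,P'),\qquad\qquad
(i\,P\,j\,P')\;\mapsto\;(P),\,(P'),
\]
where $P,P'$ are strings of prongs. In the first case two zeroes merge and their
orders add. In the second case $w$ is called a \emph{loop}. A zero of order $m$
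then splits into two zeroes of total order $m-2$, and the genus drops by one.

The contraction creates two new sectors between adjacent prongs, one opening
upwards and one downwards. On a surface in $\xfami(\rho/w)$ there is a simple
upward path from the first to the second. Indeed, the set reached by upward paths
lies above each piece of its boundary, which is horizontal. So the boundary is
empty by Stokes' theorem for $\alpha$.

Graft along this path and glue the two horizontal ends of the inserted strip.
The result is a surface in $\xfami(\rho)$ with horizontal saddle connection $w$.
Its form $\beta$ does not depend on the path. By \eqref{convex} and a partition
of unity we obtain a continuous map
\[
\iota_w:\quad\xfami(\rho/w)\quad\longrightarrow\quad\xfami(\rho),
\]
which is canonical up to homotopy and sends twists to twists. For the same reason,
if a set $D$ of letters is contracted successively, the composite $\iota_D$ does
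not depend on the order.

\begin{defi}
A \emph{$D$-wall} of $X$ is a component $W$ of $\xfami(\rho/D)$ with
$\iota_D(W)\subset X$. It comes with a homomorphism $Q(W)\to Q(X)$.
\end{defi}

\begin{lemma}\label{marked}
Let $X$ have a marked point and at least one other zero. Forgetting the marked
point induces an isomorphism on $Q$. If $w$ joins the marked point to another
zero, then $X$ has a $w$-wall $W$ with $Q(W)\cong Q(X)$.
\end{lemma}

\begin{proof}
The forgetful map is a fibre bundle whose fibre is a punctured surface, and every
twist lifts to a twist. The fundamental group of the fibre is generated by the
upward curves $c_k$. Pushing the point along $c_k$ is the quotient of the twists
along the two parallel copies of $c_k$. This proves the first claim. The map
$\iota_w$ changes $\beta$ only by marking a point on a prong. So it is a section
up to homotopy and a change of names.
\end{proof}

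A \emph{diagram} $\sigma$ of $X$ is the set of the $N$ horizontal saddle
connections of a surface in $X$ which consists of one horizontal cylinder. Each
is recorded by its two prongs, and for $N\geq2$ these pairs are letters. They
appear in two cyclic orders on the two boundaries of the cylinder. We call these
the \emph{rows} and read both from left to right. Marked points correspond to
pairs of letters which are consecutive, in the same order, in both rows.

The surfaces with diagram $\sigma$ form a connected set $L_\sigma$, whose
fundamental group is generated by a twist. Deleting a proper subset $D$ from both
rows gives a diagram $\sigma-D$ for $\rho/D$, and $\iota_D$ maps $L_{\sigma-D}$
into $L_\sigma$. We say that $\sigma$ \emph{belongs} to the $D$-wall containing
$L_{\sigma-D}$.

Let $\tilde X\to X$ be the cover with group $Q(X)$. Every $L_\sigma$ lifts to
$\tilde X$. A wall $W\to X$ lifts if $Q(W)\to Q(X)$ is trivial. A lift of $W$
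induces a lift of $L_\sigma$ for each $\sigma$ belonging to $W$, and it is
determined by any one of these, which can be prescribed.

\begin{prop}\label{reduction}
Let $g\geq2$. Then $X$ has a diagram. Suppose that lifts of all $L_\sigma\subset X$
are chosen so that, for each wall $Y$ of size $3$, those belonging to $Y$ are
induced by one lift of $Y$. Then $Q(X)=1$.
\end{prop}

\begin{proof}
Let $\zfami$ be the manifold of pairs of a point of $\tilde X$ and a maximal
horizontal cylinder on its surface. Denote the core by $\gamma$.

We first show that $\zfami$ is connected. Consider pairs $(x,c)$ of a point of
$\tilde X$ and an upward curve. Twists lift to closed loops. So if $a,b$ cross
once, then $(x,a)$ and $(x,b)$ can both be joined to $(x,a+b)$. For generic $x$
all pairs $(x,c)$ are thus joined, by Lemma \ref{surgery}. Every surface has an
upward curve, and it persists under deformation. Hence the space of pairs is
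connected. Grafting along $c$ and rotating the resulting cylinder to the
horizontal shows the same for $\zfami$.

The points of $\gamma$ whose upward vertical leaf returns to $\gamma$ without
meeting a zero form $k$ open intervals. Here $k\leq N$ is the number of vertical
separatrices which arrive from $\gamma$. The intervals sweep out $k$ rectangles,
which we call \emph{strips}. The part of the surface not covered by their
closures is bounded by vertical saddle connections missing $\gamma$. It needs at
least two of these, so it is empty if $k\geq N-1$. Let $\zfami_k$ be the locus with
$k$ strips. Strips persist, so $\zfami_{\geq k}$ is open and $\zfami_k$ is closed
in it.

We show next that $\zfami_{\geq N-1}$ is connected. Let $k\leq N-2$. Near a point
of $\zfami_k$, the width of each strip is the least abscissa of the zeroes on its
right side minus the greatest abscissa of those on its left side. This is a
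concave function of the periods. The sum of the widths is at most the length of
$\gamma$, with equality exactly on $\zfami_k$. So $\zfami_k$ is locally convex. It
has empty interior, and it separates locally only where it is a hyperplane.

It is not a hyperplane at a point where the strips cover the surface. For on a
linear subspace contained in $\zfami_k$ each width is linear, so all saddle
connections on the sides of the strips stay vertical. There are $N-k\geq2$ of
them. Their complement is connected, so their real periods are independent.

Every component of $\zfami_k$ contains such a point. To reach it, perturb the
real periods inside the uncovered part to rational values, so that this part
becomes a union of vertical cylinders. Shear these generically and shrink their
widths to zero, one after the other. The generic shear prevents zeroes from
colliding, and the strips are not affected.

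So a path which crosses $\zfami_k$ can instead run alongside it to a point where
it does not separate locally, and return on the other side. Induction on $k$
shows that $\zfami_{\geq N-1}$ is connected.

On $\zfami_N$ each side of a strip contains exactly one zero. Deform linearly to
$1$ the lengths of all vertical segments between a zero and $\gamma$. The result
has one horizontal cylinder. So each component of $\zfami_N$ determines a lift of
some $L_\sigma$, and all lifts occur.

On the hypersurface $\zfami_{N-1}$ there is one vertical saddle connection missing
$\gamma$. It borders at most two strips. Changing vertical lengths within
$\zfami_{N-1}$, we can put the two zeroes of each other strip at the same height.
Now cross the hypersurface by changing only real periods, and on both sides
deform the lengths to $1$ as before. Along the whole path $N-3$ strips are spanned
by horizontal saddle connections, forming a set $D$ of letters. Removing these
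strips gives a path in a $D$-wall of size $3$, whose image under $\iota_D$ has the
same forms $\beta$ as our path.

Hence, by hypothesis, if one side determines a chosen lift then so does the
other. Since $\zfami_{\geq N-1}$ is connected, every lift is a chosen one. So
$\tilde X$ has one sheet.
\end{proof}

\section{discriminant complements}

From now on we denote strata and their components by the orders of the zeroes
alone. Put $\theta_i=m_i+1$. The names single out a coordinate $z_i$ at the
$i$-th zero with $\omega=d(z_i^{\theta_i})$. Filter the ring of regular functions
on the complement of the zeroes by giving $u_i=1/z_i$ the degree $1/\theta_i$.
The associated graded ring
\[
R\quad=\quad\bigoplus R_s\quad\subset\quad\CC[u_1]\times\dots\times\CC[u_n]
\]
defines a quasi-homogeneous Gorenstein curve singularity \cite[Thm.~1.1]{cy}. By
the residue theorem and Riemann--Roch,
\begin{equation}\label{dual}
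\text{$R_s$ and $R_{1-s}$ are annihilators of each other under }
\textstyle\sum\theta_ic_ic_i',
\end{equation}
where $c_i,c_i'$ are the coefficients on the branches with $s\theta_i\in\ZZ$. So
$R$ is determined by its parts of degree at most $1/2$. Let $\theta_i\geq2$ and
$k=\lceil\theta_i/2\rceil$. By \eqref{dual}, either $u_i^k$ occurs in an element of
$R$, or $u_i^{\theta_i-k}\in R$. Hence, in the absence of marked points,
\begin{equation}\label{mult}
\operatorname{mult}R\quad\leq\quad\textstyle\sum\lceil\theta_i/2\rceil .
\end{equation}

Let $B$ be the miniversal base of $R$, let $B^-$ be its part of negative weight,
and let $\Delta$ be the locus of singular fibres. We use three known facts.
\begin{enumerate}
\item
$B^-$ classifies filtered algebras together with an isomorphism of their graded
algebra with $R$, see \cite{pin} and \cite[Appendix]{loo}. Thus $B^--\Delta$ maps
bijectively onto the set of labelled differentials with graded ring $R$, compare
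\cite[Thm.~1.1]{cy}. The isomorphism with $R$ fixes the leading terms of the $z_i$,
hence the scale of $\omega$ and the names.
\item
Smoothing components of $B$ have dimension equal to the Milnor number, which is
$d$, see \cite[Section 2.6]{gre}.
\item
A Gorenstein curve singularity of multiplicity $e\geq3$ has embedding dimension
at most $e-1$. So it is a complete intersection if $e\leq4$, and it is Pfaffian of
codimension $3$ or a complete intersection if $e=5$ \cite{be}. In these cases $B$
is smooth and $B^-$ is an affine space.
\end{enumerate}
At a node of a fibre, $\omega$ has simple poles with non-zero residues. Nearby
smooth fibres contain a long cylinder, and its twist is a meridian of $\Delta$.

\begin{lemma}\label{cone}
If only finitely many rings $R$ occur on $X$, all of multiplicity at most $5$,
then $Q(X)=1$.
\end{lemma}

\begin{proof}
One ring occurs on a dense open subset. For this ring $B^--\Delta\to X$ is
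birational, hence surjective on $\pi_1$. As $B^-$ is an affine space, it suffices
to show that the general fibre over each divisor in $\Delta$ has one node.

We have $\dim B^-=d=\dim B$, so $B^-=B$. By openness of versality and the
$\CC^*$-action, the family is versal for the singularities of every fibre. In the
Pfaffian case a fibre is a local complete intersection unless the skew matrix has
corank at least $5$ somewhere. This condition has codimension $10$ on matrices,
hence codimension at least $10-4$ in the base. For complete intersections the
general point of the versal discriminant corresponds to a single node \cite{icis}.
\end{proof}

\begin{prop}\label{base}
Let $X$ be the stratum $(0)$ or a labelled component without marked points. Then
$Q(X)=1$ in each of the following cases:
\begin{enumerate}
\item $X$ is $(0)$ or a hyperelliptic component,
\item $N\leq9$ and the orders are neither $(1,1,1,1)$ nor $(2,2,2)$,
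\item $X$ lies over $(6,2)^{ev}$.
\end{enumerate}
\end{prop}

\begin{proof}
We check the hypotheses of Lemma \ref{cone}. In the first case $R$ is the
singularity $A_d$. With one zero it is monomial. With two zeroes it is determined
by the leading term $(u_1,cu_2)$ of the hyperelliptic function, and $c^g=-1$ by
\eqref{dual}.

In the second case \eqref{mult} gives multiplicity at most $5$, and we may assume
that $X$ is not hyperelliptic. A degree which involves one branch leaves two
choices for $R_s$. There are at most two zeroes of odd order, so $R_{1/2}$ is zero
or one of two isotropic lines. A degree $0<s<1/2$ involves two branches only for
the orders $(2,2)$ and $(3,3)$, with $s=1/\theta_1$. There $R_s=0$, since a
function with simple poles at the two zeroes would make $X$ hyperelliptic.

In the third case $\theta=(7,3)$, so each degree $0<s<1$ involves at most one
branch. The even theta characteristic $3p_1+p_2$ has a non-constant section. It
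has degree less than $1/2$, which lowers the bound \eqref{mult} from $6$ to $5$.
\end{proof}

\begin{prop}\label{fermat}
We have $Q(X)=1$ over $(1,1,1,1)$, and $Q(X)\cong\ZZ^2$ over $(2,2,2)^{ev}$.
\end{prop}

\begin{proof}
For $(1,1,1,1)$ the ring is determined by the isotropic plane
$R_{1/2}\subset\CC^4$. This gives a morphism $X\to M$ to one ruling
$M\cong\PP^1$ of a quadric surface.

For $(2,2,2)^{ev}$ the ring is determined by $R_{1/3}$. This is a line because
$h^0(p_1+p_2+p_3)=2$. If it is spanned by $x=(c_iu_i)$, then $x^3\in R_1$. So by
\eqref{dual} we get a morphism to the Fermat cubic
\[
M\quad=\quad\{\,c_1^3+c_2^3+c_3^3=0\,\}\quad\subset\quad\PP^2 .
\]

In both cases every point of $M$ defines, by \eqref{dual}, a graded Gorenstein
ring of multiplicity at most $4$. These rings form a flat family of complete
intersections. Adding general constants to their equations gives local sections
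over $M$ with values in $\xfami(\rho)$. The fibres $B^--\Delta$ are irreducible.
So $X\to M$ is onto, with irreducible fibres and local sections. For such a
morphism of smooth varieties, with general fibre $F$, the sequence
\[
\pi_1F\quad\longrightarrow\quad\pi_1X\quad\longrightarrow\quad\pi_1M
\quad\longrightarrow\quad1
\]
is exact \cite[Lemma 1.5(C)]{nori}.

The general ring is the plane singularity $\prod_{i=1}^4(y-\lambda_ix)$,
respectively $\prod_{i=1}^3(y-\lambda_ix^2)$. Its unfolding of negative weight
contains $1,x,y$, so the general singular fibre has one node. Hence $\pi_1F$ is
generated by twists. All twists are conjugate by Theorem \ref{pres}, so the image
of $\pi_1F$ is $T(X)$. Thus $Q(X)\cong\pi_1M$.
\end{proof}

\section{deletion steps}

We call a labelled component, or any of its diagrams, \emph{hyperelliptic} if it
has genus one or becomes a hyperelliptic component when the marked points are
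forgotten. The \emph{reduced size} is the size without marked points. The
hyperelliptic components of reduced size $3,4,5,6,7$ have orders $(2)$, $(1,1)$,
$(4)$, $(2,2)$, $(6)$.

For a letter $a$ of a diagram, let $\Gamma_a$ be the inversion graph of the other
letters, both rows being read from $a$. Two letters $a,b$ are \emph{twins} if $b$
is isolated in $\Gamma_a$. Equivalently, the same letters lie between $a$ and $b$
in both rows. A \emph{pattern} is a non-hyperelliptic subdiagram of five letters.
It lies in $(4)^{odd}$ and has no marked point.

\begin{lemma}\label{pattern}
\begin{enumerate}
\item
A diagram is hyperelliptic if and only if it arises from two mutually reversed
rows by subdividing letters.
\item
In a non-hyperelliptic diagram every letter lies in a pattern, and so does every
pair of letters which are not twins.
\end{enumerate}
\end{lemma}

\begin{proof}
On a hyperelliptic component without marked points the involution acts as $-1$ on
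relative homology. The letters of a diagram are independent there. So each is
preserved, and the rows are reversed. Conversely, reversed rows admit the rotation
of the cylinder by $\pi$ as hyperelliptic involution. This proves (1).

Call four vertices $x,y,r,s$ of a graph an \emph{obstruction} if $xy$ and $rs$ are
edges and $r$ is adjacent to neither $x$ nor $y$. A graph has no obstruction if
and only if it is complete multipartite apart from isolated vertices. By (1) this
holds for $\Gamma_a$ if the diagram is hyperelliptic.

Conversely, let $\Gamma_a$ have no obstruction, and remove the marked points by
merging letters. If a vertex were isolated, then the letters on one of its two
sides would span no edge, which gives a marked point. If a part contained two
letters, then any letter between them in either row would be in the same part,
which again gives a marked point. So $\Gamma_a$ is complete and the rows are
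reversed.

The patterns containing $a$ thus correspond to the obstructions in $\Gamma_a$. It
remains to show that there is no obstruction at all if some non-isolated vertex
$p$ lies in none. Taking $r=p$, the non-neighbours of $p$ span no edge. Taking
$x=p$, each of them is isolated or adjacent to all neighbours of $p$. So in any
obstruction $r$ is a neighbour of $p$. We could then replace $s$ by $p$, a
contradiction.
\end{proof}

By (1), the image under $\iota_w$ of a non-hyperelliptic component is
non-hyperelliptic. If a component of genus at least $2$ has hyperelliptic image,
the reduced size grows by at most one.
\medskip

We need Boissy's extension \cite{boi} of the spin parity to labelled surfaces, in
the following relative form. Remove discs around the zeroes. The horizontal
direction defines a spin structure on the rest, and the names identify the framed
boundaries of any two members of $\xfami(\rho)$. They have the \emph{same parity}
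if gluing one to the mirror image of the other gives Arf invariant $0$. As the Arf
invariant is an additive bordism invariant, there are at most two classes, and the
following hold.
\begin{itemize}
\item
Two surfaces have the same parity if and only if their images under $\iota_w$ do.
Indeed $\iota_w$ attaches the same framed band to both.
\item
If all orders are even, the classes are those of the usual spin parity. If this
holds for both $\rho$ and $\rho/w$, then $\iota_w$ preserves the spin parity.
\item
Shifting the names by one step at a zero of odd order changes the parity. It
changes the gluing along a circle on which the spin structure does not bound.
\end{itemize}

Call a component \emph{ordinary} if it is non-hyperelliptic or has reduced size at
most $5$. The classification in \cite{kz} and \cite[Thm.~1.3]{boi} yields:
\begin{itemize}
\item
$\xfami(\rho)$ has at most one ordinary component of each parity.
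\item
It has non-hyperelliptic components of both parities if $g\geq4$, or if $g=3$ and
some order is odd.
\item
The hyperelliptic components of reduced size $5,6,7$ are even. The stratum $(2)$
and the non-hyperelliptic components of $(4)$ and $(2,2)$ are odd.
\end{itemize}

\begin{lemma}\label{meet}
Let $X$ be non-hyperelliptic and let $v$ be a letter of its scheme. Then $X$ has a
$v$-wall which is non-hyperelliptic or has reduced size at most $6$.
\end{lemma}

\begin{proof}
If $\xfami(\rho/v)$ has non-hyperelliptic components of both parities, one of them
maps to $X$. Otherwise its non-zero orders are $(2)$, $(1,1)$, $(4)$ or $(2,2)$.
For $(2)$, the component $X$ has genus $3$ and even orders, so both are odd. In the
other cases both parities occur. So some component has an image of the parity of
$X$.

This image lies in $X$ unless it is hyperelliptic of reduced size $7$. In that
case the component has non-zero orders $(2,2)$, and we shift the names at one of
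the two double zeroes. This preserves the parity. In the image diagram it moves
$v$ to another place in one row only, so the rows are no longer reversed. The new
image lies in $X$.
\end{proof}

Fix a non-hyperelliptic $X$ without marked points and a letter $v=(i,j)$. Let
$\sigma$ be a diagram of $X$.

\begin{defi}
A subset $D\subset\sigma$ is \emph{removable} if $\sigma-D$ is non-hyperelliptic
and $v$ is a letter of $\rho/D$. Its complement is then called \emph{sufficient}.
\end{defi}

Let $a$ be the letter of $\sigma$ starting at $i$, and $b$ the one ending at $j$.
Let $A$ and $A'$ be the sets of letters after $b$ and before $a$ in the two rows.
If $a=b$, these consist of all other letters. The prongs $i,j$ become adjacent
precisely when $A$ or $A'$ is deleted. So a set is sufficient if and only if it
contains $a$, $b$ and a pattern, and meets both $A$ and $A'$.

\begin{prop}\label{connected}
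Suppose that $N\geq10$, or that $X$ lies over $(2,2,2)^{odd}$ and $v$ is a loop.
Then:
\begin{enumerate}
\item outside any three letters of $\sigma$ there is a removable letter,
\item the graph of removable letters and removable pairs is connected.
\end{enumerate}
\end{prop}

\begin{proof}
Let $N\geq10$. We look for a small sufficient subset of a sufficient subdiagram
$\tau$, twins being understood in $\tau$.
\begin{itemize}
\item If $a=b$, take a pattern containing $a$.
\item If $a,b$ are distinct and not twins, take a pattern containing both. It has
no marked point, so it meets $A$ or $A'$. Add a letter of the other set.
\item If $a,b$ are twins, then $A\cap\tau=A'\cap\tau$. If some $c$ in this set is
not a twin of $a$, take a pattern containing $a,c$ and add $b$.
\end{itemize}
Each time we get at most six letters. In the remaining case $b$, $A\cap\tau$, $a$
are consecutive in the same order in both rows. Then $\tau$ has at least
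$|A\cap\tau|+1\geq2$ marked points, and seven letters suffice. This case does not
occur for $\tau=\sigma$, which proves (1).

Suppose that it occurs for $\tau=\sigma-x$. Deleting a letter creates at most two
marked points, one in each row. This forces $A=A'=\{x,c\}$ for some $c$. A
sufficient subset of $\tau$ with at most seven letters omits some $x'\in\tau$,
which is not $c$. So $x$ is joined to a letter $x'\notin A$, for which the
remaining case cannot occur.

For (2) it is therefore enough to consider sufficient sets $S,S'$ of at most six
letters, and to join the letters outside $S$ to those outside $S'$. Each of the
two complements spans a complete graph, so we are done if they meet. Otherwise
$N=10$, and
\[
S=\{a,b\}\cup F,\qquad S'=\{a,b\}\cup F'
\]
with disjoint sets $F,F'$ of four letters.

Assume that no pair $\{x,y\}$ with $x\in F$, $y\in F'$ is removable. The sets $A$
and $A'$ meet both $F$ and $F'$. So each such pair equals $A$, equals $A'$, or
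meets all patterns. Choose $y$ which is in no pair of the first two kinds. Then
every pattern of $\sigma-y$ contains $F$. By Lemma \ref{pattern}, the other five
letters of $\sigma-y$ are pairwise twins. They cut both rows into five gaps with
the same contents. At least three gaps contain at most one letter, and each of
these gives a marked point. But $\sigma-y$ has at most two marked points.
\medskip

Now let $X$ lie over $(2,2,2)^{odd}$, and let $v$ be a loop at the zero $z$. Deleting
one letter, or two letters which are not both loops, leaves genus at least $3$,
with odd spin parity or with orders $(2,1,1)$. The result is not hyperelliptic.

Both $A$ and $A'$ are paths from $z$ to $z$. Neither is a single letter, for it
would join two adjacent prongs of $z$. So all letters except $a,b$ are removable,
which gives (1). If $A$ or $A'$ has two letters, these are both loops or both not
loops. Hence any removable loop forms a removable pair with any removable
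non-loop. A removable non-loop exists, since a row visits three zeroes. This
proves (2) if there is a removable loop. If there is none, the graph has at least
seven vertices and lacks at most two edges.
\end{proof}

\section{proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We use induction on $N$. By Lemma \ref{marked} and Props.~\ref{base} and
\ref{fermat}, we may assume that $X$ is non-hyperelliptic and has no marked point.
We may also assume that either $X$ lies over $(2,2,2)^{odd}$, or $N\geq10$ and $X$
does not lie over $(6,2)^{ev}$. We have to show that $Q(X)=1$.
\medskip

\emph{Choice of a letter.}
Choose $v$ by the first of the following rules which applies.
\begin{enumerate}
\item[(a)] For $(2,2,2)^{odd}$, take a loop.
\item[(b)] For $(2,2,1,1)$, join the two simple zeroes so that the $v$-wall is
$(2,2,2)^{odd}$. This is possible, since changing the outgoing prong changes the
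parity of the wall.
\item[(c)] If a zero has order $m\geq4$, split it into orders $1$ and $m-3$.
\item[(d)] If some order is odd, join two zeroes other than this one. There are
at least three zeroes, since all orders are at most $3$ and $N\geq10$.
\item[(e)] Otherwise there are at least four zeroes, all of order $2$. Join two of
them.
\end{enumerate}
In case (a) the $v$-wall is $(2,2,0,0)^{odd}$. In the other cases $\rho/v$ has no
marked point and size at least $9$, hence genus at least $4$. So $X$ always has a
unique non-hyperelliptic $v$-wall $U$. It does not lie over $(2,2,2)^{ev}$, so
$Q(U)=1$. For every letter $w$ of $\rho/v$ we claim:
\begin{enumerate}
\item[(i)] every $\{v,w\}$-wall of $X$ of reduced size at most $7$ is ordinary,
\item[(ii)] every ordinary $\{v,w\}$-wall of $X$ is a wall of $U$.
\end{enumerate}
A counterexample to (i) is even and has non-zero orders $(2,2)$ or $(6)$. In
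cases (a) and (b) the parity excludes this. In the other cases it has size at
least $8$ and at most two marked points. So it has orders $(2,2,0,0)$, $(6,0)$ or
$(6,0,0)$. Then $\rho/v$ has orders $(2,2,2)$, $(8)$ or $(6,2)$, contrary to the
choice of $v$.

For (ii), the image of an ordinary wall in $\xfami(\rho/v)$ has the parity of $U$.
It is non-hyperelliptic, or hyperelliptic of reduced size at most $6$. The latter
is excluded by the parity in case (a) and by the genus in the other cases.
\medskip

\emph{Lifting the walls.}
Let $w$ be a removable letter of a diagram $\sigma$, and let $W$ be the $w$-wall
to which $\sigma$ belongs. We claim that $Q(W)\to Q(X)$ is trivial. By induction
we need only consider $W$ over $(2,2,2)^{ev}$, possibly with marked points.

If $W$ has no marked point, then $X$ lies over $(6,2)^{ev}$ or $(2,2,1,1)$. The
first was excluded. In the second, $\rho/v$, $\rho/w$ and $\rho/\{v,w\}$ all have
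even orders. Then $W$ has the spin parity of $U$, which is odd. So this does not
occur either.

If $W$ has a marked point, then $w$ is a loop, and $X$ lies over $(4,2,2)$ or
$(2,2,2,2)$. Let $w'$ be a letter joining a marked point of $W$ to a zero not
touched by $w$. By Lemma \ref{marked} there is a $w'$-wall $Z$ of $W$ with
$Q(Z)\cong Q(W)$. The map $Z\to X$ factors through a $w'$-wall of $X$, which has
orders $(6,2)$ or $(4,2,2)$. That wall has trivial $Q$ by induction. The claim
follows.
\medskip

\emph{Gluing the lifts.}
Fix a lift of $U$ to $\tilde X$. For $W$ as above, Lemma \ref{meet} and (i) give
an ordinary $v$-wall $Z_W$ of $W$. It is unique, because its parity is determined
by $W$. By (ii) it is also a wall of $U$. Let $s_W$ be the lift of $W$ which
agrees on $Z_W$ with the lift of $U$.

Let $\{w,w'\}$ be a removable pair of $\sigma$. Let $W,W',W''$ be the walls for
$w$, $w'$ and $\{w,w'\}$ to which $\sigma$ belongs. Choose a $v$-wall $Z''$ of $W''$
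as in Lemma \ref{meet}. Its image under $\iota_{w'}$ lies in a $v$-wall of $W$
which is non-hyperelliptic or has reduced size at most $7$. By (i) this wall is
$Z_W$. In the same way $Z''$ maps to $Z_{W'}$. So $s_W$ and $s_{W'}$ both agree on
$Z''$ with the lift of $U$. Hence they agree on $W''$ and induce the same lift of
$L_\sigma$. By Prop.~\ref{connected}(2), all removable letters of $\sigma$ induce
one and the same lift of $L_\sigma$, and we choose this lift.

Finally let $Y$ be a $D$-wall of size $3$, and let $\sigma$ belong to it. By
Prop.~\ref{connected}(1) some $w\in D$ is removable for $\sigma$. The map $Y\to X$
factors through the corresponding wall $W$. So $w$ is removable for every diagram
belonging to $Y$, and all their chosen lifts are induced by $s_W$. Now
Prop.~\ref{reduction} gives $Q(X)=1$.
\end{proof}

\section{orbifold fundamental groups and genus $4$}

\begin{proof}[Proof of Corollary \ref{artin}]
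Realise the permutation by an admissible segment on a generic surface. By
Theorems \ref{main} and \ref{pres} and Lemmas \ref{surgery} and \ref{iso}, the
twists $t_1,\dots,t_d$ generate $\pi_1X$. By \eqref{rel}, adjacent generators
satisfy the braid relation and the others commute. They are all conjugate, so
$H_1(X,\ZZ)$ is cyclic.

The group $\pi_1X$ is finitely presented and $G(q)$ is finitely generated. So $K$
is finitely generated as a normal subgroup. Being central, it is a finitely
generated abelian group. Hence $G(q)$ is finitely presented, and finitely many of
the relations \eqref{rel} suffice once the $t_c$ are expressed in $t_1,\dots,t_d$.

Adding the differentials with one non-separating node and simple poles there gives
a smooth partial compactification of $X$ \cite{bcggm}. A twist is a meridian of its
boundary, so it is simply connected. Then so is every smooth compactification,
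since the fundamental group of a smooth complete variety is a birational invariant.
\end{proof}

\begin{proof}[Proof of Corollary \ref{minimal}]
On a curve with canonical divisor $(2g-2)p$, a labelled differential is the same
as a non-zero tangent vector $\partial/\partial z_1$ at $p$. So a component of
$\PP\hfami_g(2g-2)$ is the orbifold quotient of a labelled component $X$ by
$\CC^*$. The homotopy sequence
\[
\ZZ\quad\longrightarrow\quad\pi_1X\quad\longrightarrow\quad\piorb(X/\CC^*)
\quad\longrightarrow\quad1
\]
and Corollary \ref{artin} give the claim.
\end{proof}

For an arbitrary component $\hfami$ of a stratum, $\pi_1X$ is the kernel of the
action of $\piorb\hfami$ on the prongs. So Theorem \ref{main} says that a loop is
a product of twists if and only if it returns each prong to itself, unless
$\hfami$ is $\hfami_4^{ev}(2,2,2)$, possibly with marked points. In that component
L\"onne's trigonal locus is dense. He describes it by the curves
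$y^3+p(x)y+q(x)=0$ with $\deg p\leq4$ and $\deg q\leq6$ \cite{loe}. The Fermat cubic of Prop.~\ref{fermat}
records the modulus of their leading part, together with the names of the prongs.

\end{document}
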